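\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introthm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E_\infty}
\newcommand{\G}{\widehat{\mathbf G}}
\newcommand{\Gm}{\widehat{\mathbf G}_m}
\newcommand{\GQ}{\widehat{\mathbf G}{}^{\mathcal Q}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Zx}{\mathbf Z_p^\times}
\newcommand{\Sph}{\mathbf S}
\newcommand{\sO}{\mathcal O}
\newcommand{\OO}{\mathfrak O}
\newcommand{\hO}{\widehat{\mathfrak O}}
\newcommand{\MFG}{\mathcal M_{\mathrm{FG}}}
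\newcommand{\Mor}{\mathcal M^{\mathrm{or}}_{\mathrm{FG}}}
\newcommand{\Mm}{\mathcal M^{\mathrm{mult}}_{\mathrm{FG}}}
\newcommand{\MQ}{\mathcal M^{\mathcal Q}_{\mathrm{FG}}}
\newcommand{\CP}{\mathbf{CP}^\infty}
\newcommand{\B}{\mathrm B}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\fib}{fib}

\title[Spectral formal groups in finite chromatic height]{The spectral moduli stack of formal groups\\ in finite chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moduli stack of one-dimensional formal groups over $p$-complete $L_n^f$-local $\E$-rings, at every prime and every height. Up to sheafification, it is the union of two $\Zx$-gerbes, glued along the $K(1)$-local locus. One consists of forms of the multiplicative group. The other consists of forms of the Quillen formal group, and the telescope conjecture holds over every ring that maps to it. We deduce that the $T(n)$-localization of the unoriented spectral deformation ring of a formal group of height $n$, completed at the closed point, is $E_n^{h\Zx}$. For $n=1$ this is the theorem of Mahowald and Miller.
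\end{abstract}

\maketitle

\section*{Introduction}

In this paper we determine which formal groups exist over $\E$-rings of finite chromatic height. A \textit{formal group} will always be a one-dimensional formal group in the sense of Lurie \cite[Section 1.6]{Ell2}, and $\MFG(A)$ denotes the space of formal groups over an $\E$-ring $A$.

There are two basic examples. The multiplicative group $\Gm$ is defined over the sphere spectrum $\Sph$. The Quillen formal group $\GQ_A=\Spf(A^{\CP})$ is defined over any complex periodic $\E$-ring $A$. Lurie singles out the second by an additional structure, an \textit{orientation}. Gregoric \cite{Gre} showed that the moduli stack $\Mor$ of oriented formal groups encodes much of chromatic homotopy theory, including the Adams--Novikov spectral sequence and Quillen's theorem.

The target of the forgetful map $\Mor\to\MFG$ is much less well understood, and \cite{Gre} ends by pointing to this gap. Its completed local rings are the unoriented spectral deformation rings $R^{\mathrm{un}}$, from which Lurie builds the Lubin--Tate spectra. They are produced by a representability theorem, which says little about their homotopy type. It is also unclear from the definition how restrictive it is to ask for an orientation. We show that in finite chromatic height it is hardly a restriction: wherever a formal group is not multiplicative, its orientations form a Galois cover.

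Fix a prime $p$, and let $\CAlg_{\le n}$ be the $\infty$-category of $p$-complete $L_n^f$-local $\E$-rings. It contains all $T(m)$-local and all $K(m)$-local $\E$-rings for $1\le m\le n$.

\begin{introdef}
A \textit{geometric point of height $m\ge 1$} of an $\E$-ring $A$ is an $\E$-ring map $A\to E$ to a Lubin--Tate spectrum of height $m$ whose residue field is algebraically closed of characteristic $p$. Let $\Mm(A)$, resp.\ $\MQ(A)$, be the subspace of $\MFG(A)$ of those formal groups which are equivalent to $\Gm$, resp.\ to $\GQ_E$, at every geometric point.
\end{introdef}

\begin{introthm}[Theorems \ref{two}, \ref{galois}, \ref{gluing} and Corollary \ref{stack}]\label{main}
Let $\G$ be a formal group over $A\in\CAlg_{\le n}$.
\begin{enumerate}[label=(\roman*)]
\item\label{m1} At every geometric point $A\to E$, the formal group $\G_E$ is equivalent to $\Gm$ or to $\GQ_E$.
\item\label{m2} There is a canonical decomposition
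$$A\simeq A^{\mathrm{mult}}\times_{L_{T(1)}A}A^{\mathcal Q},$$
where $A^{\mathrm{mult}}$ and $A^{\mathcal Q}$ are the initial $p$-complete $A$-algebras over which $\G$ belongs to $\Mm$ and to $\MQ$ respectively.
\item\label{m3} If $\G\in\MQ(A)$, then its $p$-completed orientation classifier $\hO$ is a descendable $\Zx$-Galois extension of $A$. In particular $A\simeq\hO^{h\Zx}$.
\item\label{m4} If $\G\in\MQ(A)$, then $A$ is $L_n$-local.
\end{enumerate}
Consequently, after sheafification for descendable covers on $\CAlg_{\le n}$, we have
$$\MFG\;\simeq\;\B\Zx\coprod_{\mathcal U_1\times \B\Zx}\big(\mathcal U_n\times\B\Zx\big),$$
where $\mathcal U_m$ is the locus of $L_m$-local rings. The map $\Mor\to\MFG$ becomes the universal $\Zx$-torsor over the second piece.
\end{introthm}

No evenness, periodicity or finiteness is assumed of $A$. Part \ref{m1} has no classical counterpart: the ring $\pi_0(E)$ carries formal groups of every height, and at most two of them lift to $E$. For $n\ge 2$, the two pieces of $\MFG$ lie over different loci, because the telescope conjecture fails \cite{BHLS}.

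\begin{proof}[Sketch of proof]
Over $E$, the Cartier dual of the double loop space $\Omega^2\G$ gives a second formal group $\G{}^*$. Using power operations, we prove that the Hasse invariants satisfy
$$\Ha(\G)\cdot\Ha(\G{}^*)=\Ha(\GQ_E)$$
up to a unit. The right-hand side is a unit or irreducible, so one of $\G$ and $\G{}^*$ has height one. This gives \ref{m1}. To pass from points to rings, we show that $\Omega(\G[p])$ is $T(n)$-locally finite. Its rank separates the two cases, which leads to \ref{m2}. On $\MQ$ it is \'etale, which implies that the reduced functions on $\Omega^2\G$ are built from copies of the orientation classifier. We show separately that these reduced functions always form a faithful module. This gives \ref{m3}, and \ref{m4} follows because $\hO$ is complex orientable.
\end{proof}

Applied to the universal deformation, Theorem \ref{main} computes telescopic localizations of Lurie's rings.

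\begin{introthm}[Theorem \ref{deformation}]\label{mainB}
Let $R^{\mathrm{un}}$ be the spectral deformation ring of a formal group of height $n$ over a perfect field $\kappa$ of characteristic $p$, and let $E_n$ be the associated Lubin--Tate spectrum. Let $\mathfrak m=(p,u_1,\dots,u_{n-1})$ be the maximal ideal of $\pi_0(R^{\mathrm{un}})$. Then
$$\big(L_{T(n)}R^{\mathrm{un}}\big)^\wedge_{\mathfrak m}\simeq E_n^{h\Zx},$$
where $\Zx$ acts as the center of the Morava stabilizer group. For odd $p$, the group $\pi_iL_{T(n)}(R^{\mathrm{un}}/\mathfrak m)$ is $\kappa$ if $i\equiv 0$ or $-1$ modulo $2p-2$, and vanishes otherwise.
\end{introthm}

The spectral deformation ring of $\Gm$ over $\mathbf F_p$ is the $p$-complete sphere. In that case Theorem \ref{mainB} reads $L_{T(1)}\Sph\simeq \mathrm{KU}_p^{h\Zx}$, which is the height one telescope conjecture, proved by Mahowald \cite{Mah} and Miller \cite{Mil}. So their theorem holds at all heights, once the sphere is read as a deformation ring.

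Our methods say nothing about $\MFG$ over $\mathbf F_p$-algebras. They also do not give the algebro-geometric proof of Quillen's theorem asked for in \cite{Gre}, since we use Lubin--Tate spectra throughout.

\subsection*{Relationship to prior work}
Spectral formal groups, orientation classifiers and the rings $R^{\mathrm{un}}$ are due to Lurie \cite{Ell2}, and the description of $\Mm$ follows directly from his results. The stack $\Mor$ and its finite height loci are studied in \cite{Gre, Gre2, Gre3}. Grossman-Naples \cite{GN} considers isogenies that need not preserve orientations, between elliptic curves that are assumed oriented. Ravenel and Wilson \cite{RW} obtained formal groups of dimension $\binom{n-1}{i-1}$ from the spaces $K(\Z,i+1)$; see also \cite{BL, HL}. The one-dimensional members of that family are the two groups in Theorem \ref{main}\ref{m1}. Cartier duals of formal groups over $R^{\mathrm{un}}$ appear in the work of Moulinos \cite{Mou}. A proof of the height one telescope conjecture by algebraic $K$-theory was recently given in \cite{KT}.

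Our two main tools are the chromatic Nullstellensatz of Burklund, Schlank and Yuan \cite{BSY} and the power operation $\delta$ of Carmeli, Schlank and Yanovski \cite{CSY}. Several arguments adapt known ones. The isogeny in Lemma \ref{factor} is Ando's construction \cite{Ando}, and the resulting factorization of $p$ is that of Tate and Oort \cite{TO}. Proposition \ref{tate} extends Kuhn's Tate vanishing theorem \cite{Kuhn}, using the idea from \cite{CSY} of lowering a $p$-adic valuation with $\delta$. The splitting in Proposition \ref{faithful} is modeled on the higher cyclotomic extensions of \cite{CSY2}. Lemma \ref{Cbar} is an analogue of the fact that $\CP$ has the Bousfield class of the sphere, which we believe goes back to Hopkins \cite{Hop}.

\section{Loop spaces of formal groups}

We first collect the results that we use from the literature, and then study the algebras of functions on $\Omega\G$ and $\Omega^2\G$.

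\subsection{Chromatic preliminaries}
All rings and algebras are $\E$, unless they are visibly discrete. Quotients such as $A/(a,b)$ are iterated cofibers. Whenever a height $n\ge1$ is fixed, $V$ denotes a finite spectrum of type $n$. For a nonempty finite set $I$ of positive integers, $L_I$ denotes localization at $\bigoplus_{m\in I}T(m)$. Thus $\CAlg_{\le n}$ consists of the $L_{\{1,\dots,n\}}$-local rings.

Recall that $L_n^f$ and $L_n$ are smashing, that $X\otimes V$ is $T(n)$-local if $X$ is $L_n^f$-local, and that a complex orientable $L_n^f$-local ring is $L_n$-local \cite{Rav, Rav2}. The following hold for every $T(n)$-local ring $A$.
\begin{itemize}
\item[(N1)] If $A\ne0$, then $A$ has a geometric point of height $n$.
\item[(N2)] A dualizable $T(n)$-local $A$-module $M$ which vanishes at all geometric points of height $n$ is zero.
\item[($\delta$)] There is an operation $\delta$ on $\pi_0(A)$, natural in $A$, with $\delta(k)=(k-k^p)/p$ for $k\in\Z$.
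\end{itemize}
The first two follow from the theorem of \cite{BSY} that geometric points jointly detect nilpotence of maps between compact $T(n)$-local modules. For (N2), apply it to the identity of $M\otimes V$. The third is in \cite[Section 4]{CSY}.

By a \textit{line bundle} over $A$ we mean a projective $A$-module of rank one.

\begin{lemma}\label{odd}
Let $\omega$ be a line bundle over an $L_n^f$-local ring $A$. If $\Sigma\omega\simeq A$ as $A$-modules, then $A=0$.
\end{lemma}

\begin{proof}
Taking symmetric monoidal dimensions gives $-1=1$ in $\pi_0(A)$. So $A$ is rationally trivial and has no geometric points. By (N1) it is $T(m)$-acyclic for all $m$.
\end{proof}

\subsection{Preorientations}
Let $\mathrm{Lat}$ be the category of finitely generated free abelian groups.

\begin{definition}
A \textit{strict Hopf algebra} over $A$ is a functor $\mathrm{Lat}\to\CAlg_A$ that preserves finite coproducts. We denote it by its value on $\Z$, which is a commutative and cocommutative Hopf algebra. We write $[p]^*$ for the endomorphism induced by $p:\Z\to\Z$.
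\end{definition}

For an augmented $A$-algebra $X$, let $\BAR(X)=A\otimes_XA$. This is the suspension in the pointed $\infty$-category of augmented $A$-algebras.

\begin{cons}\label{loops}
A formal group $\G$ over $A$ gives a functor from $\mathrm{Lat}$ to augmented $A$-algebras, sending $\Z^r$ to the algebra $\sO_r$ of functions on $\G{}^r$. Write $\sO=\sO_1$, and let $\omega$ be the dualizing line of $\G$. Zariski locally on $A$ there is a coordinate $x$. Then $\sO_r$ is a product of copies of $A$, we have $\pi_*(\sO_r)=\pi_*(A)[[x_1,\dots,x_r]]$, and $A\simeq\sO_r/(x_1,\dots,x_r)$. It follows that $\Z^r\mapsto\BAR(\sO_r)$ is a strict Hopf algebra, whose formation commutes with base change. Set
$$\Lambda=\BAR(\sO),\qquad C=\BAR(\Lambda),\qquad \Theta=\Lambda\otimes_{[p]^*,\Lambda}A.$$
The augmentation ideal $J$ of $\Lambda$ is equivalent to $\Sigma\omega$ as an $A$-module, and $[p]^*$ acts on it as multiplication by $p$. The $1$-skeleton of the bar construction gives the \textit{Bott map} $\beta:\Sigma J\to C$, which satisfies $[p]^*\beta=p\beta$.

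By \cite[Section 4.3]{Ell2}, the algebra $C$ classifies preorientations of $\G$, and $\OO=C[\beta^{-1}]$ classifies orientations. Over any $A$-algebra $B$, an orientation exists only if $B$ is complex periodic, and it is then the same thing as an equivalence $\GQ_B\simeq\G_B$ \cite[Propositions 4.3.21 and 4.3.23]{Ell2}.
\end{cons}

\begin{cons}\label{action}
Augmented algebras are tensored over pointed spaces, and $C=S^1\otimes\Lambda$. The map $S^1=\B\Z\to\B\Z_p$ is a $p$-adic equivalence, so $C^\wedge_p\simeq(\B\Z_p\otimes\Lambda)^\wedge_p$. Hence the discrete group $\Zx$ acts on $C^\wedge_p$ by $A$-algebra automorphisms. The Bott map is the assembly map for this tensoring, so it is equivariant. In particular $a\in\Zx$ sends $\beta$ to $a\beta$, and the action passes to $\OO^\wedge_p$.

Let $\mu\subset\Zx$ be the torsion subgroup, and let $g=1+p$ for odd $p$ and $g=5$ for $p=2$. As usual, $(-)^{h\Zx}$ means homotopy fixed points for the dense subgroup $\mu\times g^{\Z}$.
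\end{cons}

\subsection{The two basic examples}
For a profinite set $X=\varprojlim X_j$, let $\Cont(X,A)$ be the $p$-completion of $\varinjlim A^{X_j}$. An $A$-algebra map from $\Cont(X,A)$ to a $p$-complete algebra is a compatible system of idempotents. In particular, the space of such maps is discrete.

\begin{lemma}\label{quillen}
Let $A$ be complex periodic and $\G=\GQ_A$. Then $\Lambda\simeq A^{S^1}$, and
$$\Theta^\wedge_p\simeq\Cont(\Z/p,A),\qquad C^\wedge_p\simeq\Cont(\Z_p,A),\qquad\OO^\wedge_p\simeq\Cont(\Zx,A).$$
The Bott map corresponds to the identity function $s$ of $\Z_p$, and $\Zx$ acts by scaling.
\end{lemma}

\begin{proof}
We have $\sO=A^{\CP}$, and the Gysin sequence shows that $A\otimes_{\sO}A\to A^{S^1}$ is an equivalence. Under it, $[p]^*$ is induced by the map of degree $p$. Thus $\Theta$ and $C$ are obtained by base change from $\Sph\otimes_{\Sph^{S^1}}\Sph^Y$, where $Y\to S^1$ is the connected covering with fiber $F=\Z/p$ and $F=\Z$ respectively.

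Local systems on $S^1$ are modules over $\Sph[T^{\pm1}]$, and the constant one is the compact module $\Sph[T^{\pm1}]/(T-1)$. By Morita theory \cite{DG}, the map $\Sph\otimes_{\Sph^{S^1}}\Sph^Y\to\Sph^F$ is therefore the inclusion of the torsion part
$$\varinjlim_k\,\fib\big((T-1)^k:\Sph^F\to\Sph^F\big)\longrightarrow\Sph^F.$$
For $F=\Z/p$ this is a $p$-adic equivalence, since $T-1$ is nilpotent modulo $p$. For $F=\Z$, the source is a sum of copies of $\Sph$, and its $\pi_0$ is the ring of integer-valued polynomials. By Mahler's theorem its $p$-completion is $\Cont(\Z_p,\Sph)$. The Bott class takes the value $k$ on the loop of degree $k$, so it is $s$. Finally, the action of $\Zx$ is already defined on $\Cont(\Z_p,\Sph)$, where it is determined by its effect on $s$.
\end{proof}

The \textit{Hasse invariant} $\Ha(\G)$ is a section of $\pi_0(\omega^{p-1})/p$. In a coordinate, it is the coefficient of $x^p$ in the $p$-series, taken modulo $p$.

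\begin{lemma}[Lurie]\label{mult}
Let $A$ be $p$-complete, and suppose that $\Ha(\G)$ is invertible. Then equivalences $\Gm\simeq\G$ over $p$-complete $A$-algebras are classified by the $p$-completion of a pro-finite-\'etale $\Zx$-torsor over $A$. For $\G=\Gm$ we have $\Lambda\simeq A[S^1]$ and $\Theta\simeq A[\B\Z/p]$.
\end{lemma}

\begin{proof}
By \cite[Sections 2.3 and 4.4]{Ell2}, such formal groups are equivalent to formally connected $p$-divisible groups of height one. Cartier duality \cite[Section 6]{Ell1} identifies these with \'etale $p$-divisible groups of height one, that is, with $\Z_p$-local systems of rank one \cite[Section 2.5]{Ell2}. The last assertion holds because $\BAR(\sO_{\Gm})\simeq\BAR(A[\Z])$, and forming group algebras preserves colimits.
\end{proof}

\subsection{A faithful module}
Let $\overline C=\Sigma(A\otimes_\Lambda J)$ be the cofiber of the unit map $A\to C$.

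\begin{lemma}\label{Cbar}
Let $\G$ be a formal group over a ring $A$, and let $N$ be an $A$-module. If $N\otimes_A\overline C$ is $T(n)$-acyclic, then so is $N$.
\end{lemma}

\begin{proof}
Let $A'$ be the Bousfield localization of $A$ in $\Mod_A$ at $T(n)\otimes N$. It is a $T(n)$-local $A$-algebra with $\Hom_A(\overline C,A')=0$, and we must show that $A'=0$. After replacing $A$ by $A'$, we may assume that $A$ is $T(n)$-local and that
\begin{equation}\label{orth}
\Hom_\Lambda(J,A)=0,\qquad\text{and hence}\qquad\Hom_\Lambda(A,A)\simeq A.
\end{equation}

The pairing $\Lambda\otimes_A\Lambda\to\Lambda\to\Lambda/A\simeq\Sigma\omega$ is perfect, since locally its matrix has the form $\left(\begin{smallmatrix}0&1\\1&*\end{smallmatrix}\right)$. Therefore $\Hom_\Lambda(X,\Lambda)\simeq\Hom_A(X,\Sigma\omega)$ for every $\Lambda$-module $X$. Applying this functor to $J\to\Lambda\to A$ gives a cofiber sequence of $\Lambda$-modules
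\begin{equation}\label{dualseq}
\Sigma\omega\to\Lambda\to Q,\qquad Q=\Hom_\Lambda(J,\Lambda).
\end{equation}
Here $\Lambda$ acts on $\Sigma\omega$ through the augmentation. As an $A$-module, $Q\simeq\Hom_A(J,\Sigma\omega)$ is free on the inclusion $J\to\Lambda$.

By \eqref{orth} we have $Q\simeq\Hom_\Lambda(J,J)$, and the generator corresponds to the identity. So the evaluation map $Q\otimes_AJ\to Q\otimes_\Lambda J\to J$ is an equivalence. It is $\Lambda$-linear for the action of $\Lambda$ on $Q$. Thus $Q\otimes_A\Sigma\omega\simeq J$ as $\Lambda$-modules, and $\Hom_\Lambda(Q,A)=0$. Now \eqref{dualseq} and \eqref{orth} give
$$A\simeq\Hom_\Lambda(\Lambda,A)\simeq\Hom_\Lambda(\Sigma\omega,A)\simeq(\Sigma\omega)^{-1},$$
and $A=0$ by Lemma \ref{odd}.
\end{proof}

\section{Formal groups over Lubin--Tate spectra}

In this section $E$ is a Lubin--Tate spectrum of height $n$ with algebraically closed residue field, and $E_0=\pi_0(E)$. We fix a formal group $\G$ over $E$. It has a coordinate $x$, because $E_0$ is local. Let $F$ be the resulting formal group law over $E_0$.

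\subsection{The dual formal group law}
We write $(-)^\vee$ for the $E$-linear dual. Recall that commutative and cocommutative bialgebras may be viewed as commutative algebras in cocommutative coalgebras \cite[Section 3.3]{Ell1}. Forming the bar construction $C=|\Lambda^{\otimes\bullet}|$ there makes $C$ into such a bialgebra. Thus $C^\vee$ is an augmented $E$-algebra, and the multiplication of $C$ gives a map of $E$-algebras $C^\vee\to(C\otimes_EC)^\vee$. Dualizing the square that defines $C$ gives a map of $E$-algebras
\begin{equation}\label{tot1}
C^\vee\to E\times_{\Lambda^\vee}E,
\end{equation}
which on augmentation ideals is dual to $\beta$.

\begin{lemma}\label{dual}
The $E$-module $C$ is free on even generators. We have $\pi_0(C^\vee)=E_0[[z]]$, where the powers of $z$ are dual to a basis of $\pi_0(C)$. On $\pi_0$, the map \eqref{tot1} is reduction modulo $z^2$.
\end{lemma}

\begin{proof}
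The $k$-th quotient in the skeletal filtration of $C$ is $(\Sigma J)^{\otimes k}\simeq\Sigma^{2k}E$. As $E$ is even, the filtration splits. Since $\pi_2(J)=0$, the ring $\pi_*(\Lambda)$ is exterior over $\pi_*(E)$ on a class of degree one. The spectral sequence of the cosimplicial algebra $(\Lambda^{\otimes\bullet})^\vee$ is multiplicative and degenerates. Its second page $\mathrm{Ext}_{\pi_*\Lambda}(\pi_*E,\pi_*E)$ is polynomial on one class of filtration one. Let $z\in\pi_0(C^\vee)$ represent a generator.
\end{proof}

The map $C^\vee\to(C\otimes_EC)^\vee$ therefore defines a formal group law $F^*$ over $E_0$.

\subsection{A product formula for Hasse invariants}
Let $F^{\mathcal Q}$ be a formal group law for $\GQ_E$. The quotient of $E^0(\B C_p)$ by the transfer ideal is
$$D=E_0[[t]]\big/\big([p]_{F^{\mathcal Q}}(t)/t\big).$$
It is a complete local ring, finite and free over $E_0$, with $D/t=E_0/p$. For a $K(n)$-local $E$-algebra $B$, the total $C_p$-power operation is additive modulo transfers. It gives a natural ring homomorphism
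$$P:\pi_0(B)\to\pi_0(B)\otimes_{E_0}D,\qquad P(b)\equiv b^p\pmod t.$$
Applying it to the coordinates of $B=\sO$, $C^\vee$ and $E^{\CP}$ gives power series $\phi$, $\phi^*$ and $\phi^{\mathcal Q}$ over $D$, without constant terms. Let $a$, $a^*$ and $a^{\mathcal Q}$ be their linear coefficients.

\begin{lemma}\label{factor}
There is an element $b\in D$ with $ab=p$ and $b\equiv\Ha(F)\pmod t$. In the same way there are elements $b^*$ for $(a^*,F^*)$ and $b^{\mathcal Q}$ for $(a^{\mathcal Q},F^{\mathcal Q})$.
\end{lemma}

\begin{proof}
The three cases are identical. The homomorphism $P:E_0[[x_1,x_2]]\to D[[x_1,x_2]]$ sends $x_i$ to $\phi(x_i)$, so it is continuous for the $(x_1,x_2)$-adic topology. Its naturality for the comultiplication gives
$$\phi(F(x_1,x_2))=(P_*F)(\phi(x_1),\phi(x_2)).$$
Since $\phi\equiv x^p\pmod t$, the kernel of $\phi$ is a finite flat commutative group scheme of order $p$ over $D$. Such a group scheme is killed by $p$ \cite{TO}. Hence $[p]_F(x)=\phi(x)w(x)$ for some $w\in D[[x]]$, and we take $b=w(0)$.
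\end{proof}

We write $\doteq$ for equality up to multiplication by a unit.

\begin{prop}\label{product}
We have $\Ha(F)\Ha(F^*)\doteq\Ha(F^{\mathcal Q})$ in $E_0/p$.
\end{prop}

\begin{proof}
Let $X$ be a nonunital $\E$-algebra over $E$, which is free as a module on one class $\xi\in\pi_0(X)$. Define $\lambda(X)\in D$ by $P(\xi)=\lambda(X)\xi$. Since $P$ is multiplicative, $\lambda(X)$ is well defined up to a unit, and $\lambda(X\otimes Y)\doteq\lambda(X)\lambda(Y)$.

Let $J$, $J^*$ and $J^{\mathcal Q}$ be the augmentation ideals of $\Lambda$, $\Lambda^\vee$ and $E^{S^1}$. Each is a nonunital algebra which is free on one odd class. Tensoring with $J^{\mathcal Q}$ is the loop functor on nonunital algebras, so $J\otimes J^{\mathcal Q}$ is the augmentation ideal of $E\times_\Lambda E$. The canonical map $\sO\to E\times_\Lambda E$ is reduction modulo $x^2$ on $\pi_0$. Using this for $\G$ and for $\GQ_E$, and using Lemma \ref{dual} for $C^\vee$, we find
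$$\lambda(J\otimes J^{\mathcal Q})\doteq a,\qquad\lambda(J^*\otimes J^{\mathcal Q})\doteq a^*,\qquad\lambda(J^{\mathcal Q}\otimes J^{\mathcal Q})\doteq a^{\mathcal Q}.$$

We claim that $\lambda(J\otimes J^*)\doteq p$. Identify the module underlying the algebra $\Lambda\otimes\Lambda^\vee$ with $\Hom_E(\Lambda,\Lambda)$. The identity of $\Lambda$ is the element $1+\xi$, where $\xi$ generates $J\otimes J^*$. The $p$-th tensor power of this element is the coevaluation of $\Lambda^{\otimes p}$. Its total power is therefore the $C_p$-equivariant composite
$$\Lambda\to\Lambda^{\otimes p}\to\Lambda$$
of comultiplication and multiplication. As $\Lambda$ is a strict Hopf algebra, this is the image of the equivariant composite $\Z\to\Z^p\to\Z$ in $\mathrm{Lat}$. Since $\mathrm{Lat}$ is an ordinary category, the latter is the constant $\B C_p$-family with value $p$. Hence $P(1+\xi)=[p]^*=1+p\xi$. By additivity $P(\xi)=p\xi$, as claimed.

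The equivalence $(J\otimes J^{\mathcal Q})\otimes(J^*\otimes J^{\mathcal Q})\simeq(J\otimes J^*)\otimes(J^{\mathcal Q}\otimes J^{\mathcal Q})$ now gives $aa^*\doteq pa^{\mathcal Q}$. Multiplying by $bb^*b^{\mathcal Q}$ gives $p^2b^{\mathcal Q}\doteq p^2bb^*$. As $D$ is $p$-torsion free, we may cancel $p^2$ and then reduce modulo $t$.
\end{proof}

\subsection{Classification at a geometric point}

\begin{theorem}\label{two}
Every formal group over $E$ is equivalent to $\Gm$ or to $\GQ_E$. These two are equivalent if and only if $n=1$.
\end{theorem}

\begin{proof}
The element $\Ha(F^{\mathcal Q})$ is a unit if $n=1$, and a unit multiple of the Lubin--Tate parameter $u_1$ if $n\ge2$. In neither case does it lie in the square of the maximal ideal of $E_0/p$. By Proposition \ref{product}, one of $\Ha(F)$ and $\Ha(F^*)$ is a unit, and both are if $n=1$.

If $\Ha(F)$ is a unit, then $\G\simeq\Gm$ by Lemma \ref{mult}, because $E_0$ is strictly henselian.

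If $\Ha(F^*)$ is a unit, then for the same reason we may choose $z$ so that $F^*=z_1+z_2+z_1z_2$. Then $\pi_0(C)$ is the tensor product of $E_0$ with the ring of integer-valued polynomials in a variable $s$, where $\binom sk$ is dual to $z^k$. By Lemma \ref{dual}, $\beta$ is the product of $s$ with a unit of $\pi_*(E)$. By Mahler's theorem, $\pi_0(L_{K(n)}C)$ is the ring of continuous functions $\Z_p\to E_0$. Its idempotents give an equivalence $L_{K(n)}\Cont(\Z_p,E)\simeq L_{K(n)}C$. Evaluation at $s=1$ is then an $E$-algebra map $C\to E$ which inverts $\beta$. This is an orientation of $\G$, so $\G\simeq\GQ_E$.

For $n\ge2$, the two groups have different heights at the closed point.
\end{proof}

We say that a formal group over a ring $A$ is \textit{multiplicative}, resp.\ \textit{orientable}, at a geometric point $A\to E$ if it becomes equivalent to $\Gm$, resp.\ to $\GQ_E$. By Theorem \ref{two}, this is decided by its height over the residue field of $E$.

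\begin{remark}\label{hasseunit}
If $A$ is $L_I$-local and $\G$ is multiplicative at all geometric points with heights in $I$, then $\Ha(\G)$ is invertible. This follows by applying (N2) to the cofiber of a lift $A\to\omega^{p-1}$ of $\Ha(\G)$. In particular $\G\in\Mm(A)$.
\end{remark}

\begin{lemma}\label{lifting}
Suppose that $A$ lies in the thick subcategory of $\Mod_A$ generated by some $A$-algebras $B_i$. If a formal group over $A$ belongs to $\Mm(B_i)$ for all $i$, then it belongs to $\Mm(A)$. The same holds for $\MQ$.
\end{lemma}

\begin{proof}
Let $A\to E$ be a geometric point of height $m$. Some $L_{T(m)}(E\otimes_AB_i)$ is nonzero, so it has a geometric point $E'$ of height $m$. The map $E\to E'$ preserves the ideal $(p,v_1,\dots,v_{m-1})$, so it induces an extension of residue fields. Such an extension does not change the height of a formal group.
\end{proof}

\section{The moduli stack in finite height}

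We now pass from geometric points to arbitrary rings. In the first three subsections we work at one height $n$. There $L=L_{T(n)}$, and a \textit{point} is a geometric point of height $n$.

\subsection{Finite Hopf algebras}

\begin{prop}\label{tate}
Let $A$ be a $T(n)$-local ring, and let $H$ be a strict Hopf algebra over $A$ which is free of finite rank $r>0$ as a module. Then $L\BAR(H)$ is a dualizable $T(n)$-local $A$-module.
\end{prop}

\begin{proof}
Let $\mathcal P$ be the $\infty$-category of $H$-modules which are perfect over $A$. The comultiplication makes $\mathcal P$ symmetric monoidal under $\otimes_A$, with unit $A$. Because of the antipode, every object $X$ is dualizable, and $H\otimes X$ is the free $H$-module on the underlying $A$-module of $X$. So the perfect $H$-modules form a thick tensor ideal $\mathcal P_0\subseteq\mathcal P$, and the Verdier quotient $\mathcal P/\mathcal P_0$ is symmetric monoidal \cite[Section I.3]{NS}.

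Let $U$ and $U'$ be the endomorphism rings of the units of $\mathcal P$ and of $\mathcal P/\mathcal P_0$. All mapping spectra in $\mathcal P$ are $T(n)$-local. The ring $U'$ is a filtered colimit of these, so it is $L_n^f$-local.

Let $d\in\pi_0(U)$ be the dimension of $H\in\mathcal P$, and let $v$ be the $p$-adic valuation of $r$. The forgetful functor induces a ring map $U\to A$. It sends $\delta^v(d)$ to the integer $\delta^v(r)$, which is prime to $p$. Since the forgetful functor is conservative, $\delta^v(d)$ is a unit. On the other hand $d$ maps to zero in $LU'$, and hence so does $\delta^v(d)$. Therefore $LU'=0$, and $U'\otimes V=0$.

It follows that $A\otimes V$ is zero in $\mathcal P/\mathcal P_0$, so it is a perfect $H$-module. Hence $\BAR(H)\otimes V$ is a perfect $A$-module. This implies the claim, because the maps $L(M^\vee\otimes_AN)\to\Hom_A(M,N)$ which test dualizability of $M$ may be checked to be equivalences after tensoring with the dual of $V$.
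\end{proof}

\begin{lemma}\label{weier}
Let $\G$ be a formal group with a coordinate over a $T(n)$-local ring $A$. Suppose that $A$ is complete with respect to an element $c\in\pi_0(A)$, and that $\G$ is orientable at every point at which $c$ is not a unit. Then:
\begin{enumerate}[label=(\alph*)]
\item\label{wa} An element of $\pi_0(A)$ is a unit if it is a unit at every point at which $c$ is not.
\item\label{wb} The $T(n)$-local $A$-module $L\Theta$ is dualizable.
\end{enumerate}
\end{lemma}

\begin{proof}
For an element $f$ as in \ref{wa}, we have $A/(f,c)=0$ by (N2). Since $A/f$ is $c$-complete, it vanishes.

Write $[p](x)=\sum c_ix^i$ and $q=p^n$. By \ref{wa}, $c_q$ is a unit. For $i<q$, the element $c$ is a unit at every point of $LA[c_i^{-1}]$, and so it is a unit in this ring. Thus the perfect module $W=A/c\otimes V$ satisfies $W[c_i^{-1}]=0$, and $c_i$ acts nilpotently on $W$.

Let $M$ be any $\pi_0(A)$-module on which the ideal $(c_1,\dots,c_{q-1})$ acts nilpotently. Filtering by the powers of this ideal shows that multiplication by $[p](x)$ is injective on $M[[x]]$, with cokernel $\bigoplus_{i<q}Mx^i$. Apply this one variable at a time to $\pi_*(W\otimes_A\sO_r)=\pi_*(W)[[x_1,\dots,x_r]]$. We find that the monomials with all exponents less than $q$ define a map
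$$A^{\oplus q^r}\to H_r:=\sO_r\otimes_{[p]^*,\sO_r}A\simeq\sO_r/([p](x_1),\dots,[p](x_r))$$
which is an equivalence after tensoring with $W$. Both sides are $T(n)$-local and $c$-complete, so the map is an equivalence. Hence $\Z^r\mapsto H_r$ is a strict Hopf algebra $H$, free of rank $q$. As $\BAR$ preserves pushouts, we have $\BAR(H)\simeq\Theta$, and Proposition \ref{tate} applies.
\end{proof}

\subsection{Separating the two cases}

\begin{prop}\label{split}
Let $n\ge2$, and let $\G$ be a formal group over a $T(n)$-local ring $A$. There is a unique decomposition $A\simeq A'\times A''$ such that $\G$ is multiplicative at all points of $A'$ and orientable at all points of $A''$. If $\G$ has a coordinate and $c\in\pi_0(A)$ lifts $\Ha(\G)$, then $A'\simeq LA[c^{-1}]$ and $A''\simeq A^\wedge_c$.
\end{prop}

\begin{proof}
By (N1), an idempotent is determined by its values at points. This gives uniqueness. Idempotents glue along Zariski covers, so we may assume that there is a coordinate. Consider the fracture square
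$$A\simeq LA[c^{-1}]\times_{L(A^\wedge_c[c^{-1}])}A^\wedge_c.$$
The multiplicative points are those at which $c$ is a unit, and all other points are orientable by Theorem \ref{two}. By (N1), it suffices to show that $A^\wedge_c$ has no multiplicative point.

So assume that $A$ is $c$-complete. By Lemma \ref{weier}\ref{wb}, the module $L\Theta$ has a dimension $d\in\pi_0(A)$. At an orientable point we have $d=p$ by Lemma \ref{quillen}, and $\delta(d)=1-p^{p-1}$. By Lemma \ref{weier}\ref{wa}, $\delta(d)$ is therefore a unit of $\pi_0(A)$. At a multiplicative point, Lemma \ref{mult} identifies $L\Theta$ with $L(E[\B\Z/p])$, which is free of rank $p^n$. There $\delta(d)=\delta(p^n)$ is divisible by $p$, since $n\ge2$. So there is no such point.
\end{proof}

\subsection{Faithfulness of the orientation classifier}

\begin{prop}\label{faithful}
Let $n\ge1$, and let $\G$ be a formal group over a $T(n)$-local ring $A$ which is orientable at all points. Then the map
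$$LC\to LC\times L\OO,$$
given by $[p]^*$ and by localization, is an equivalence. If $N$ is an $A$-module such that $N\otimes_A\OO$ is $T(n)$-acyclic, then $N$ is $T(n)$-acyclic.
\end{prop}

\begin{proof}
Both claims are Zariski local, so we may assume that there is a coordinate. By Lemma \ref{weier} with $c=0$, the algebra $L\Theta$ is dualizable. By Lemma \ref{quillen}, it becomes $E^{\Z/p}$ at every point. So its trace form is perfect, by (N2).

Let $\epsilon\in\pi_0(L\Theta)$ correspond to the augmentation under the trace form. At every point of $A$, it becomes the idempotent of the factor of $E^{\Z/p}$ picked out by the augmentation. Thus $L\Theta[(\epsilon-\epsilon^2)^{-1}]$ has no points, and Zariski descent gives $L\Theta\simeq\Theta_0\times\Theta_1$, where $\Theta_0$ is obtained by $T(n)$-locally inverting $\epsilon$. By (N2), the unit map $A\to\Theta_0$ is an equivalence, and the augmentation sends $\epsilon$ to a unit. The augmentation of $L\Theta$ is therefore the projection to the factor $\Theta_0$.

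Now consider the Puppe sequence of augmented algebras
$$\Lambda\xrightarrow{[p]^*}\Lambda\to\Theta\to C\to C,$$
whose last map is $[p]^*$ up to an automorphism of $C$. It exhibits $[p]^*:C\to C$ as a base change of the augmentation of $\Theta$. Hence $LC\simeq C_0\times C_1$, where the projection to $C_0\simeq LC$ is $[p]^*$.

Since $[p]^*\beta=p\beta$, we have $L(C_0[\beta^{-1}])=0$. By Lemma \ref{quillen}, the points of $LC$ over a given point of $A$ correspond to the elements $s\in\Z_p$. Precomposition with $[p]^*$ multiplies $s$ by $p$, so every point with $s\in p\Z_p$ factors through $C_0$. At a point of $C_1$ we thus have $s\in\Zx$, and $\beta$ is invertible there. By (N2), $\beta$ is invertible in $C_1$. This proves that $C_1\simeq L\OO$.

Suppose finally that $N\otimes_A\OO$ is $T(n)$-acyclic. By the first claim, $[p]^*$ acts on $N\otimes_AC$ as a $T(n)$-equivalence. The colimit of $\Lambda$ along the iterates of $[p]^*$ is $A\oplus J[1/p]$, which is $T(n)$-equivalent to $A$. As $\BAR$ preserves filtered colimits, the colimit of $C$ along the iterates of $[p]^*$ is also $T(n)$-equivalent to $A$. So $N\to N\otimes_AC$ is a $T(n)$-equivalence, and Lemma \ref{Cbar} applies.
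\end{proof}

\subsection{Orientations form a Galois cover}

\begin{theorem}\label{galois}
Let $I$ be a finite set of positive integers with maximum $n$. Let $\G$ be a formal group over an $L_I$-local ring $A$, which is orientable at all geometric points with heights in $I$. Set $\hO=L_I\OO$. Then:
\begin{enumerate}[label=(\alph*)]
\item\label{ga} There is a $\Zx$-equivariant equivalence of $\hO$-algebras $L_I(\hO\otimes_A\hO)\simeq L_I\Cont(\Zx,\hO)$.
\item\label{gb} The map $A\to\hO^{h\Zx}$ is an equivalence, and $A$ lies in the thick subcategory of $\Mod_A$ generated by $\hO$.
\item\label{gc} The ring $A$ is $L_n$-local, and every $T(n)$-local $A$-module is $K(n)$-local.
\item\label{gd} The formal group is orientable at geometric points of all heights, i.e.\ $\G\in\MQ(A)$.
\end{enumerate}
\end{theorem}

Statements \ref{ga} and \ref{gb} are what we mean by a \textit{descendable $\Zx$-Galois extension}.

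\begin{proof}
Over $\hO$ we have $\G\simeq\GQ$, so \ref{ga} follows from Lemma \ref{quillen}.

Let $\mathcal T\subseteq\Fun(\B\mu,\Mod_A)$ be the thick subcategory generated by the coinduced object $\prod_\mu\hO$. We claim that $\hO$, with the action of Construction \ref{action}, belongs to $\mathcal T$. For odd $p$ it is a retract of the generator, since the order of $\mu$ is invertible.

For $p=2$, the group $\mu=\{\pm1\}$ acts on $\B\Z$ as on the sign representation sphere $S^\sigma$. The Bott map thus gives an equivariant $\hO$-linear equivalence $S^\sigma\otimes\Sigma\omega\otimes_A\hO\simeq\hO$. The Tate construction
$$\hO^{t\mu}\simeq\varinjlim_k(S^{k\sigma}\otimes\hO)^{h\mu}$$
is an $L_n^f$-local ring, and we obtain $\Sigma\omega\otimes_A\hO^{t\mu}\simeq\hO^{t\mu}$. By Lemma \ref{odd}, this ring vanishes. Its unit then dies at a finite stage of the colimit, so the equivariant map $S^{-k\sigma}\otimes\hO\to\hO$ is null for some $k$. Hence $\hO$ is a retract of the cofiber $\hO^{S(k\sigma)}$. The unit sphere $S(k\sigma)$ is a finite free $\mu$-complex, which proves the claim.

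By Proposition \ref{faithful}, applied to $L_{T(m)}A$ for all $m\in I$, the functor $\Phi=L_I(\hO\otimes_A-)$ is conservative on $L_I$-local modules. On $\mathcal T$, the functor $(-)^{h\mu}$ commutes with $\Phi$, and it takes values in the thick subcategory generated by $\hO$. The fiber of $g-1$ on $\hO$ lies in $\mathcal T$. Hence $\hO^{h\Zx}$ lies in the thick subcategory generated by $\hO$, and
$$\Phi\big(\hO^{h\Zx}\big)\simeq\big(L_I\Cont(\Zx,\hO)\big)^{h\Zx}\simeq\hO=\Phi(A).$$
For the second equivalence, note that $g-1$ is split surjective on the continuous functions $\Zx\to\Z_p$, and that its kernel consists of the functions on $\mu$. This proves \ref{gb}.

The ring $\hO$ is complex orientable and $L_n^f$-local, so it is $L_n$-local. By \ref{gb}, so is $A$. Then every $A$-module is $L_n$-local, and a spectrum which is both $L_n$-local and $T(n)$-local is $K(n)$-local. This gives \ref{gc}. Finally \ref{gd} follows from \ref{gb} and Lemma \ref{lifting}.
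\end{proof}

\subsection{Gluing the heights}

\begin{theorem}\label{gluing}
Let $\G$ be a formal group over $A\in\CAlg_{\le n}$. There are idempotent algebras $A^{\mathrm{mult}}$ and $A^{\mathcal Q}$ in $p$-complete $A$-modules with
$$A\simeq A^{\mathrm{mult}}\times_{L_{T(1)}A}A^{\mathcal Q}.$$
A $p$-complete $A$-algebra $B$ is an $A^{\mathrm{mult}}$-algebra if and only if $\G_B\in\Mm(B)$, and it is an $A^{\mathcal Q}$-algebra if and only if $\G_B\in\MQ(B)$. Both hold if and only if $B$ is $T(1)$-local.
\end{theorem}

\begin{proof}
For $n=1$ this follows from Theorem \ref{two}, so let $n\ge2$. Call an $A$-algebra \textit{split} if it is a product $B'\times B''$ with $\G\in\Mm(B')$ and $\G\in\MQ(B'')$. For $m\ge2$, every $T(m)$-local $A$-algebra is split in a unique way. This follows from Proposition \ref{split}, Remark \ref{hasseunit} and Theorem \ref{galois}\ref{gd}.

Let $A_m=L_{\{m,\dots,n\}}A$. We show by descending induction that $A_m$ is split for $m\ge2$. This holds for $m=n$. For $m<n$ there is a fracture square
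$$A_m\simeq L_{T(m)}A\times_{L_{T(m)}A_{m+1}}A_{m+1}.$$
The splitting of $L_{T(m)}A_{m+1}$ is unique, so both maps to it respect the splittings. Thus $A_m$ is a product of two pullbacks, and these form a splitting by Lemma \ref{lifting}.

Write $A_2\simeq A_2'\times A_2''$ and define
$$A^{\mathrm{mult}}=L_{T(1)}A\times_{L_{T(1)}A_2'}A_2',\qquad A^{\mathcal Q}=L_{T(1)}A\times_{L_{T(1)}A_2''}A_2''.$$
The fracture square for $m=1$ gives the asserted decomposition of $A$. All geometric points of a $T(1)$-local ring have height one. So $\G\in\MQ(A^{\mathcal Q})$, by Theorem \ref{two} and Lemma \ref{lifting}.

The fiber of $A\to A^{\mathcal Q}$ is $N=\fib(A_2'\to L_{T(1)}A_2')$. For a $p$-complete $A$-algebra $B$, the module $N\otimes_AB$ is $T(1)$-acyclic. For $2\le m\le n$, its $T(m)$-localization is the multiplicative factor $(L_{T(m)}B)'$. By (N1), the map $B\to(A^{\mathcal Q}\otimes_AB)^\wedge_p$ is therefore an equivalence if and only if $\G_B\in\MQ(B)$. Taking $B=A^{\mathcal Q}$ shows that $A^{\mathcal Q}$ is idempotent, and the general case is then its universal property. The argument for $A^{\mathrm{mult}}$ is the same.

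Finally, both conditions hold exactly when $B$ has no geometric point of height at least two. By (N1), this means that $B$ is $T(1)$-local.
\end{proof}

Call a finite family $\{A\to B_i\}$ in $\CAlg_{\le n}$ a \textit{descendable cover} if the $B_i$ generate the $p$-complete $A$-modules as a thick tensor ideal. We sheafify for the resulting topology, working in a fixed universe as in \cite{Gre}. We regard $\Zx$ as the sheaf of groups corepresented by $\Cont(\Zx,\Sph)$. Let $\mathcal U_m$ be the subsheaf of the terminal sheaf which is supported on the $L_m$-local rings.

\begin{corollary}\label{stack}
The sheafifications of $\Mor$, $\Mm$ and $\MQ$ on $\CAlg_{\le n}$ are $\mathcal U_n$, $\B\Zx$ and $\mathcal U_n\times\B\Zx$ respectively. The sheafification of $\MFG$ is the pushout of the last two along $\mathcal U_1\times\B\Zx$.
\end{corollary}

\begin{proof}
The space $\Mor(A)$ is contractible if $A$ is complex periodic, and empty otherwise. A ring with a descendable cover by complex periodic rings is $L_n$-local. The converse holds because $L_n\Sph\to E_n$ is descendable, by the theorem of Hopkins and Ravenel \cite[Chapter 8]{Rav}. So $\Mor$ sheafifies to $\mathcal U_n$.

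The map $\Mor\to\MQ$ is locally surjective by Theorem \ref{galois}. By Lemma \ref{quillen}, the sheaf of automorphisms of $\GQ$ is $\Zx$. Its group law is the usual one, as can be checked at geometric points from the action on the dualizing line. This identifies $\MQ$.

The case of $\Mm$ follows in the same way from Remark \ref{hasseunit} and Lemma \ref{mult}. The torsor in that lemma is descendable, because its unit map splits as a map of modules. By Theorem \ref{gluing}, the two subsheaves cover $\MFG$, so it is their pushout along their intersection. This intersection is the part of either one over the $T(1)$-local rings, and those form $\mathcal U_1$ by Theorem \ref{galois}\ref{gc} applied to $\Gm$.
\end{proof}

\begin{remark}
The two identifications of the intersection with $\mathcal U_1\times\B\Zx$ differ by the torsor of orientations of $\Gm$. By Snaith's theorem \cite[Section 6.5]{Ell2}, this torsor is $\Spf(\mathrm{KU}_p)$.
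\end{remark}

\section{Telescopic localizations of unoriented moduli}

The results of the previous section apply to any ring that carries a formal group, including the connective rings which represent Lurie's moduli problems.

\subsection{Spectral deformation rings}

\begin{prop}\label{formula}
Let $\G$ be a formal group with a coordinate over an arbitrary $\E$-ring $R$, and let $c\in\pi_0(R)$ lift $\Ha(\G)$. Then $L_{T(1)}R\simeq(L_{K(1)}\OO)^{h\Zx}$, and for $m\ge2$ we have
$$L_{T(m)}R\simeq L_{T(m)}(R[c^{-1}])\times(L_{K(m)}\OO)^{h\Zx}.$$
\end{prop}

\begin{proof}
Since $\OO$ is complex orientable, we have $L_{T(m)}\OO\simeq L_{K(m)}\OO$. For $m=1$, apply Theorems \ref{two} and \ref{galois}. For $m\ge2$, split $A=L_{T(m)}R$ by Proposition \ref{split}. The ring $L_{T(m)}\OO$ has no multiplicative point of height $m$, so it is an algebra over $A''$. Now apply Theorem \ref{galois} to $A''$.
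\end{proof}

Let $\G_0$ be a formal group of finite height $n$ over a perfect field $\kappa$ of characteristic $p$. Its spectral deformation ring $R^{\mathrm{un}}$ is connective, carries a universal deformation $\G$ of $\G_0$, and has $\pi_0(R^{\mathrm{un}})=W(\kappa)[[u_1,\dots,u_{n-1}]]$. The orientation classifier of $\G$ is the Lubin--Tate spectrum $E_n=E(\kappa,\G_0)$, and $R^{\mathrm{un}}\to E_n$ is an isomorphism on $\pi_0$; see \cite[Sections 3 and 6.4]{Ell2}. Under Construction \ref{action}, an element $a\in\Zx$ acts on $\pi_{2j}(E_n)$ by $a^j$. By the Goerss--Hopkins--Miller theorem \cite[Section 5]{Ell2}, this is the action of the central subgroup $\Zx$ of the Morava stabilizer group.

\begin{theorem}\label{deformation}
We have $L_{T(1)}R^{\mathrm{un}}\simeq(L_{K(1)}E_n)^{h\Zx}$. For $n\ge2$ and $m\ge2$, we have
$$L_{T(m)}R^{\mathrm{un}}\simeq L_{T(m)}\big(R^{\mathrm{un}}[u_1^{-1}]\big)\times(L_{K(m)}E_n)^{h\Zx}.$$
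For every $n\ge1$, the completion of $L_{T(n)}R^{\mathrm{un}}$ at $\mathfrak m=(p,u_1,\dots,u_{n-1})$ is $E_n^{h\Zx}$. If $p$ is odd, then
$$\pi_iL_{T(n)}(R^{\mathrm{un}}/\mathfrak m)\cong\begin{cases}\kappa&\text{if } i\equiv0\text{ or }-1\pmod{2p-2},\\0&\text{otherwise.}\end{cases}$$
\end{theorem}

\begin{proof}
The first two formulas are Proposition \ref{formula}. Completion at $\mathfrak m$ kills the factor on which $u_1$ is invertible, and $E_n^{h\Zx}$ is already complete. As the action is $R^{\mathrm{un}}$-linear, we obtain $L_{T(n)}(R^{\mathrm{un}}/\mathfrak m)\simeq(E_n/\mathfrak m)^{h\Zx}$. The spectrum $E_n/\mathfrak m$ is even, and $a$ acts on $\pi_{2j}(E_n/\mathfrak m)\cong\kappa$ by $a^j$. For odd $p$, the $\mu$-invariants are the groups with $p-1$ dividing $j$, and $g-1$ acts on them by zero.
\end{proof}

\subsection{Elliptic curves}
Let $\mathcal M^s_{\mathrm{Ell}}$ be Lurie's moduli stack of strict elliptic curves \cite{Ell1}, with structure sheaf $\sO^s$. Its sheaf of orientation classifiers is the Goerss--Hopkins--Miller sheaf $\sO^{\mathrm{top}}$, whose global sections are $\mathrm{TMF}$ \cite[Section 7]{Ell2}.

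\begin{corollary}
For $m\ne2$, every strict elliptic curve over a $T(m)$-local ring is ordinary. On affine \'etale charts of $\mathcal M^s_{\mathrm{Ell}}$, there are natural equivalences
$$L_{T(1)}\sO^s\simeq(L_{K(1)}\sO^{\mathrm{top}})^{h\Zx},\qquad(L_{T(2)}\sO^s)^\wedge_{\mathrm{ss}}\simeq(L_{K(2)}\sO^{\mathrm{top}})^{h\Zx},$$
where the completion is taken along the supersingular locus.
\end{corollary}

\begin{proof}
The formal group of an elliptic curve has height at most two. By Theorem \ref{two}, it is multiplicative at every geometric point of height $m\ne2$, and Remark \ref{hasseunit} gives the first claim. The comparison maps are natural, so they may be tested on charts with a coordinate. There they are equivalences by Propositions \ref{split} and \ref{formula}.
\end{proof}

\end{document}
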